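\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{TA}{Theorem A}
\newtheorem*{TB}{Theorem B}
\newtheorem*{TC}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntt}[thm]{Notation}
\newtheorem{qst}[thm]{Question}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\coker}{\operatorname{coker}}

\begin{document}

\title{Symplectic structures on simply connected six-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed, simply connected, smooth six-manifold with torsion-free homology and $b_2\ge2$ is symplectic if and only if it has a cohomology class of degree two with nonzero cube. The manifold is not stabilized and its smooth structure is not changed. For instance, $Y\times S^2$ is symplectic for every closed simply connected four-manifold $Y$ with $b_2(Y)>0$. The forms are obtained by gluing two projective threefolds along a surface whose symplectic monodromy is as large as possible.
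\end{abstract}
\maketitle

\section{Introduction}

Bertelson and Meigniez \cite{BM}, extending a result of Eliashberg and Murphy \cite{EM}, proved that on a closed manifold every nondegenerate $2$-form is homotopic to a conformal symplectic structure with any prescribed nonzero Lee class. The zero class is the existence problem for symplectic structures, which goes back to Thurston \cite{Th}. We solve it for a large and natural class of six-manifolds.

\subsection{Existence of symplectic structures}
A closed symplectic $2n$-manifold is almost complex and has a class $a\in H^2$ with $a^n\ne0$. Taubes \cite{Ta} found further obstructions in dimension four. Whether there are any in higher dimensions is a well-known question; see \cite[Problem 2.7]{HT} and, for a recent account, \cite{Gh}.

Theorem A in Section \ref{existence} says that there are none for simply connected six-manifolds with torsion-free homology and $b_2\ge2$. These manifolds are all almost complex, so the only condition is that the cubic form on $H^2$ be nonzero.

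The closest earlier results known to us prescribe some of the invariants of a symplectic six-manifold: the fundamental group (Gompf \cite{Go}), the Chern numbers (Halic \cite{Ha}), or the conditions $c_1=0$ and $b_3=0$ (Fine and Panov \cite{FP}). Here we prescribe the diffeomorphism type.

\subsection{Prescribing the invariants of a symplectic sum}
Let $D$ be an ample divisor in a projective threefold $X$. We blow up $X$ along a sequence of spheres in $D$, and glue the result to a second copy of $X$ by a symplectomorphism of $D$. Theorem B in Section \ref{sums} shows that, if $D$ has enough symplectomorphisms, then all the Wall--Jupp invariants of the sum can be chosen freely, except for two numbers $L^3$ and $p_1\cdot L$, where $L$ is proportional to the canonical class.

Gluings of this kind come from Kawamata and Namikawa \cite{KN} and Kovalev \cite{Ko}, where $D$ is a K3 surface. The successive blow-ups are the wall crossings of Guillemin and Sternberg \cite{GS}. The way in which Lagrangian spheres lower $b_3$ is modelled on the conifold transitions of Smith, Thomas and Yau \cite{STY}.

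\subsection{Threefolds with large monodromy}
The two remaining numbers are the main difficulty. Taking $D$ of very high degree makes $p_1\cdot L$ very negative, whereas we need $p_1\cdot L/L^3$ close to $0$. Theorem C in Section \ref{ends} provides suitable threefolds. They are blow-ups of $S\times\PP^1$, where $S$ is a surface of positive signature in the style of Hirzebruch \cite{Hi}, and $D$ has small degree along $S$ and large degree along $\PP^1$.

The symplectomorphisms of $D$ come from two kinds of Lagrangian spheres, built in Section \ref{spheres}. The first are matching spheres in a long Lefschetz fibration. They rest on monodromy theorems of Banerjee and Salter \cite{BS} and of Calderon and Salter \cite{CS}, and on Hurwitz moves as used by Auroux \cite{Au}. The second kind crosses every fibre. It comes from a uniform version of the approximately holomorphic sections of Donaldson \cite{Do} and of Auroux, Gayet and Mohsen \cite{AGM}.

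\begin{ntt}
Cohomology has integer coefficients unless otherwise stated. A divisor, its line bundle and its class share the same symbol, and $K$ denotes the canonical class. The hyperbolic plane is $U=\Z e\oplus\Z f$, with $e^2=f^2=0$ and $e\cdot f=1$. Throughout, $k\in\{1,2\}$.
\end{ntt}

\section{Elements of six-dimensional topology and lattice theory}

\subsection{Six-manifolds}
Let $\mathcal M$ be the class of closed, oriented, simply connected smooth six-manifolds with torsion-free homology. For $M\in\mathcal M$, let $\mu$ be the trilinear cup form on $H=H^2(M)$, and put $p(h)=\langle p_1(M)h,[M]\rangle$.

\begin{thm}[Wall \cite{Wa}, Jupp \cite{Ju}]\label{WJ}
A manifold $M\in\mathcal M$ is determined up to orientation-preserving diffeomorphism by $(H,\mu,p,w_2,b_3)$. Every integral lift $W$ of $w_2$ satisfies $W^3\equiv p(W)\pmod{48}$.
\end{thm}

\begin{lem}\label{cubes}
On a finitely generated free abelian group, consider the pairs $(\mu,p)$ of a symmetric trilinear form and a linear form such that $4\mu(h,h,h)\equiv p(h)\pmod{24}$ for all $h$. They form a group generated by finitely many pairs $(x^3,4x)$, with $x$ an integral linear form.
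\end{lem}

\begin{proof}
Let $x_i$ be coordinates. Using $x=x_i+x_j+x_l$, remove the coefficients $\mu_{ijl}$ with distinct indices. The congruence gives $\mu_{iij}\equiv\mu_{ijj}\pmod2$, so these are removed using $x=x_i\pm x_j$. Then $x=x_i$ removes $\mu_{iii}$, and what is left is $(0,p)$ with $24\mid p$. Finally, the pair of $2x_i$ minus eight times the pair of $x_i$ is $(0,-24x_i)$.
\end{proof}

\subsection{Lattices}
\begin{lem}\label{planes}
Let $\Lambda$ be a unimodular lattice of signature $(b^+,b^-)$, and let $\Lambda'$ be a sublattice containing a characteristic vector. If $\min(b^+,b^-)\ge2\rk\Lambda'+s$, then $\Lambda'^\perp$ contains $U^s$.
\end{lem}

\begin{proof}
We may assume that $\Lambda'$ is primitive and that $s\ge1$. There is a primitive isotropic sublattice of rank $\min(b^+,b^-)$. Its intersection with $\Lambda'^\perp$ has rank greater than $\rk\Lambda'$, so it has nonzero image in $\Lambda/\Lambda'$ modulo every prime. It therefore contains a vector $e$ that is primitive in $\Lambda/\Lambda'$. By unimodularity, $e\cdot y=1$ for some $y\in\Lambda'^\perp$. Since $y^2$ is even, $e$ and $y$ span a copy of $U$. Split it off and repeat.
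\end{proof}

For a nondegenerate even lattice $\Lambda_0$, let $O^\#(\Lambda_0)$ be the group of isometries that act trivially on the discriminant group and have real spinor norm $1$. The convention is that reflections in $(-2)$-vectors have norm $1$. This group contains the Eichler transvections
$$t(e,v):x\mapsto x-(v\cdot x)e+(e\cdot x)v-\tfrac12v^2(e\cdot x)e\qquad(e^2=e\cdot v=0).$$
\emph{Eichler's criterion} \cite[Proposition 3.3]{GHS} states that, if $\Lambda_0\supset U^2$, the $O^\#$-orbit of a primitive vector $v$ is determined by $v^2$ and by the class of $v/d$ in the discriminant group, where $v\cdot\Lambda_0=d\Z$.

\begin{thm}[Ebeling \cite{Eb}; see also \cite{Be}]\label{Ebeling}
Let $\Delta$ be a set of $(-2)$-vectors that spans $\Lambda_0$ and is a single orbit of the group $G$ generated by its reflections. Suppose that $\Delta$ contains a distinguished system of vanishing cycles of the singularity $x^3+y^3+z^4$. Then $G=O^\#(\Lambda_0)$ and
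$\Delta=\{\delta:\delta^2=-2,\ \delta\cdot\Lambda_0=\Z\}$.
\end{thm}

\subsection{Ends}
\begin{dfn}
An \emph{end} is a triple $(X,L,D)$, where $X$ is a simply connected smooth projective threefold with $H^3(X)=0$, $L$ is an ample class, and $D$ is a smooth ample divisor in the class $N=kL-K_X$. We put
$$\ell=2LN^2,\qquad V=2L^3,\qquad P=2p_1(X)L-3\ell.$$
\end{dfn}

By the Lefschetz theorem, $D$ is simply connected, and $A=H^2(X)$ is a primitive sublattice of the unimodular lattice $\Lambda=H^2(D)$. Write $\rho=\rk A$ and $\lambda=L|_D$. Then $K_D=k\lambda$, so $\lambda^\perp$ is even. Let $\omega_D$ be the restriction to $D$ of a K\"ahler form in the class $L$. By Moser's theorem, $(D,\omega_D)$ depends neither on this form nor on the smooth member of $|N|$, up to symplectomorphisms that fix $A$. We also use the bilinear form $q(a,a')=Laa'$ on $A$.

\begin{dfn}
Let $r\ge2$ and $\beta\ge0$. An end is \emph{$(r,\beta)$-rich} if the following hold.
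\begin{itemize}
\item[(R1)] Every element of $O^\#(\lambda^\perp)$ is induced by a symplectomorphism of $D$. A class $C$ with $C\cdot\lambda^\perp=\Z$ is represented by a Lagrangian sphere if $(\lambda\cdot C,C^2)=(0,-2)$, and by a symplectic sphere if $(\lambda\cdot C,C^2)=(1,-2-k)$.
\item[(R2)] There is a class $v\in A$ with $L^2v=1$. For some integer $\kappa>0$, the $q$-orthogonal of $L$, $K_X$, $v$ contains a copy of $U^{r-1}$ with its form multiplied by $\kappa$.
\item[(R3)] $\ell\ge c_r$, $\ \min b^\pm(D)\ge4\rho+c_r$, and $b_2(D)\ge\ell+2\rho+\beta+c_r$.
\end{itemize}
Here $c_r$ is a constant, depending only on $r$, that is fixed in Section \ref{sums}.
\end{dfn}

Call a pair $(V,P)$ \emph{admissible} if $V$ is even and
$$P\equiv V\pmod{48}\quad(k=1),\qquad P\equiv4V\pmod{24}\quad(k=2).$$
The pair of an end is admissible. Indeed, it equals $(L^3,p_1L)$ for a double cover of $X$ branched along $2N$, whose canonical class is $kL$, and the congruence of Theorem \ref{WJ} is the integrality of the index of a Dirac operator.

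\section{Existence of symplectic structures}\label{existence}

\begin{TA}
Let $M$ be a closed, simply connected, smooth six-manifold with torsion-free homology and $b_2(M)\ge2$. Then $M$ admits a symplectic form if and only if some class in $H^2(M)$ has nonzero cube. In that case $M$ admits infinitely many symplectic forms that are pairwise inequivalent under deformations and diffeomorphisms.
\end{TA}

\begin{proof}[Proof, using Theorems B and C]
The condition is necessary. Assume that it holds, orient $M$, and put $H=H^2(M)$.

If $M$ is spin, take $k=2$. The map $h\mapsto h^3$ is then linear modulo $2$, so it vanishes on some nonzero class $\bar L\in H/2H$. If $M$ is not spin, take $k=1$ and $\bar L=w_2$. Then $\bar L^3=Sq^2(w_2^2)=(Sq^1w_2)^2=0$, since $w_2$ has an integral lift.

As $\rk H\ge2$, the primitive lifts of $\bar L$ have dense directions. Choose such lifts $L_i$, of unbounded norm, whose directions tend to a class of positive cube. The pairs $(V_i,P_i)=(L_i^3,p(L_i))$ are admissible by Theorem \ref{WJ}. They satisfy $V_i\to\infty$ and $P_i/V_i\to0$.

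By Theorem C, infinitely many of these pairs belong to $(b_2(M),b_3(M))$-rich ends. For each of them, Theorem B gives a symplectic form on $M$ with $c_1=-kL_i$. The numbers $c_1^3=-k^3V_i$ distinguish infinitely many of these forms.
\end{proof}

\begin{cor}
If $Y$ is a closed simply connected smooth four-manifold with $b_2(Y)>0$, then $Y\times S^2$ is symplectic.
\end{cor}

This includes $Y=\#^n\C\PP^2$, which is not symplectic for $n\ge2$.

\section{Prescribing the invariants of a symplectic sum}\label{sums}

\begin{TB}
Let $M\in\mathcal M$ have $b_2(M)=r\ge2$, and let $L_M\in H^2(M)$ be a primitive class with $w_2\equiv kL_M\pmod 2$. Suppose that some $(r,b_3(M))$-rich end has $V=L_M^3$ and $P=p(L_M)$. Then $M$ has a symplectic form with $c_1=-kL_M$.
\end{TB}

\subsection{Blowing up and gluing}
Let $(X,L,D)$ be an end. Let $\psi$ be an isometry of $\Lambda$ induced by a symplectomorphism, and let $C_1,\dots,C_n\in\Lambda$ satisfy $\sum C_j=N+\psi N$. Define
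$$\Phi:A\oplus A\oplus\Z^n\to\Lambda,\qquad\Phi(a,a',m)=a-\psi a'-\sum m_jC_j.$$
Its kernel contains $\tau=(N,-N,1,\dots,1)$.

\begin{lem}\label{walls}
Suppose that $\coker\Phi$ is torsion-free. Suppose also that $\ker\Phi\otimes\R$ contains an element $h_0=(a,a',m)$ with $m_1>\dots>m_n$, such that each $C_j$ is represented either by a symplectic sphere, or by a Lagrangian sphere with $w_j\cdot C_j>0$, where
$$w_j=a-m_jN-\sum_{i<j}(m_i-m_j)C_i.$$
Then there is a symplectic manifold $M'\in\mathcal M$ with
$$H^2(M')=\ker\Phi/\Z\tau,\qquad b_3(M')=2\rk\coker\Phi,\qquad c_1=-k(L,L,0).$$
For any $h=(a,a',m)\in\ker\Phi$, put $y_j=a-\sum_{i<j}m_iC_i$ and $d_j=(N-\sum_{i<j}C_i+C_j)\cdot C_j$. Then
\begin{align}
h^3&=a^3+a'^3+\sum_j\big(-3m_j^2\,y_j\cdot C_j+m_j^3d_j\big),\label{mu}\\
p(h)&=p_1(X)(a+a')+\sum_j\big(-3\,y_j\cdot C_j+m_jd_j\big).\label{p}
\end{align}
\end{lem}

\begin{proof}
\emph{The symplectic form.} Let $\mathcal U$ be a convex $C^0$-neighbourhood of $\omega_D$ among closed $2$-forms, consisting of symplectic forms. If $D$ lies in a six-manifold $Y$, call a class $\Omega\in H^2(Y;\R)$ \emph{good} if it contains a symplectic form whose restriction to $D$ lies in $\mathcal U$. By Moser's theorem, the restriction can then be any element of $\mathcal U$ in its class. We use two standard operations.

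(a) If $\Omega$ is good, $t>0$, and $(\Omega+tD)|_D$ has a representative in $\mathcal U$, then $\Omega+tD$ is good. Indeed, join the two elements of $\mathcal U$ by a segment $\varpi_s$, $0\le s\le t$. Choose connection forms $\alpha_s$ on the normal circle bundle $Q$ of $D$ with $d\alpha_s=-\partial_s\varpi_s$. The form $\varpi_s+\alpha_s\wedge ds$ on $Q\times[0,t]$ is symplectic. Insert this collar in place of $D$ and collapse the circles at its far end.

(b) Let $\Omega$ be good, and let $C\subset D$ be symplectic for a form of $\mathcal U$ in the class $\Omega|_D$. Let $\tilde D\cong D$ be the proper transform in the blow-up along $C$. Then $\Omega+\delta\tilde D$ is good for small $\delta>0$. To see this, add $\delta$ times a fixed closed form dual to $D$, and blow up with weight $\delta$. The form on $\tilde D$ is the symplectic cut of the form on $D$ along $C$. It is isotopic to that form minus $\delta$ times a fixed Thom form of $C$.

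Choose closed forms $\beta_j$ in the classes $w_j$, with $\beta_j$ positive on the sphere $C_j$ when this sphere is Lagrangian. For small $\varepsilon>0$, each form $\omega_D+\varepsilon\beta_j$ lies in $\mathcal U$ and makes $C_j$ symplectic. Fix $m_{n+1}<m_n$. We blow up $C_1,\dots,C_n$ in turn, with exceptional divisors $E_j$. Before the $j$-th blow-up, $D$ has class $D_j=N-\sum_{i<j}E_i$. Put
$$\Omega_j=L+\varepsilon\Big(a-\sum_{i<j}m_iE_i-m_jD_j\Big).$$
Then $\Omega_j|_D=\lambda+\varepsilon w_j$ and $\Omega_{j+1}=\Omega_j+\varepsilon(m_j-m_{j+1})D_{j+1}$. For small $\varepsilon$ the class $\Omega_1$ is good, so by (b) and (a) all the $\Omega_j$ are good.

In the final blow-up $Y$, the normal class of $D$ is $-\psi N$, and $\Omega_{n+1}|_D=\psi(\lambda+\varepsilon(a'+m_{n+1}N))$. Give a second copy of $X$ a symplectic form, close to the K\"ahler one, in the class $L+\varepsilon(a'+m_{n+1}N)$. The two copies of $D$, identified by $\psi$, are then symplectomorphic and have opposite normal bundles. Let $M'$ be the symplectic sum \cite{Go}.

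\emph{The topology.} A fibre of $E_n$ meets $D$ once, so $Y\setminus D$ is simply connected. The group $\pi_1(X\setminus D)$ is normally generated by a meridian. Hence $\pi_1(M')=1$.

The sum is the general fibre of a family with smooth total space and central fibre $M_0=Y\cup_DX$ \cite[Theorem 2.1]{IP}. Identify $(a,m)$ with $a-\sum m_jE_j\in H^2(Y)$. By Mayer--Vietoris, $H^2(M_0)=\ker\Phi$ and $H^3(M_0)=\coker\Phi$. The collapsing map $M'\to M_0$ has circle fibres over $D$, which gives exact sequences
$$H^0(D)\to H^2(M_0)\to H^2(M')\to0,\qquad0\to H^3(M_0)\to H^3(M')\to H^2(D).$$
The component $X$ of $M_0$ is dual to the primitive class $\tau$, which therefore vanishes on $M'$. This gives $H^2(M')$, and shows that the homology is torsion-free. The value of $b_3$ follows from $\chi(M')=2\chi(X)+2n-2\chi(D)$.

The canonical class of the total space restricts to $K+D=kL$ on both components. Its Pontryagin class restricts to $p_1+D^2$ on each, and the two terms $D^2h$ cancel. So $h^3$ and $p(h)$ are sums over the two components. Finally, blow up a curve $C$ of normal degree $d$, and replace a class $y$ by $y-mE$. Then $y^3$ changes by $-3m^2\,y\cdot C+m^3d$, and $p_1y$ changes by $-3\,y\cdot C+md$.
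\end{proof}

\subsection{Proof of Theorem B}
Put $H=H^2(M)$, and let $\mathcal P\cong\Z^{r-1}$ be the group of linear forms on $H$ that vanish on $L_M$. Fix $h_0\in H\otimes\R$ such that $x\mapsto x(h_0)$ is injective on $\mathcal P$. Let $x_1,\dots,x_e\in\mathcal P$ be generators as in Lemma \ref{cubes} for $H/\Z L_M$, with $x_i(h_0)>0$. Put $s=1+r+e$. The constant $c_r$ is chosen larger than $2s$ and than the number of lines used explicitly below.

We shall define linear maps $a,a':H\to A$ and
$$n=b_2(D)-2\rho+1+r-\tfrac12b_3(M)$$
\emph{walls}. Each wall has a class $C_j\in\Lambda$ and a \emph{position} $m_j\in\mathcal P$. The positions are distinct, and the walls are ordered by decreasing $m_j(h_0)$. There are $\ell$ \emph{lines}, which will satisfy $(\lambda\cdot C,C^2)=(1,-2-k)$. The other walls are \emph{roots}, with $(\lambda\cdot C,C^2)=(0,-2)$. The isomorphism $H\to H^2(M')$ will be $h\mapsto(a(h),a'(h),m(h))$.

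\medskip\emph{Step 1: the gluing map.}
By Lemma \ref{planes}, $A^\perp$ contains $U^{\rho-1}$, with bases $e_i',f_i'$. Choose $v_i\in\lambda^\perp$, orthogonal to these planes, such that the forms $x\mapsto v_i\cdot x$ are a basis of $(A/\Z\lambda)^*$. The product $\psi$ of the transvections $t(e_i',v_i)$ sends $x\in A$ to $x-\sum(v_i\cdot x)e_i'$. So $A\cap\psi A=\Z\lambda$, and $A'=A+\psi A$ is primitive of rank $2\rho-1$. By (R1), $\psi$ is induced by a symplectomorphism.

Take a class of degree $1$ with respect to $\lambda$. Add to it $e+\nu f$, where $e,f$ span a plane $U$ orthogonal to it and to $A'$. For suitable $\nu$ we obtain a class $c$ with $\lambda\cdot c=1$ and $c^2=-2-k$, such that $A'\oplus\Z c$ is primitive. Choose $U^s$ orthogonal to $A'\oplus\Z c$, with bases $e_\alpha,f_\alpha$. Then, as a group,
$$\Lambda=A'\oplus\Z c\oplus U^s\oplus\bigoplus\Z z_i,$$
with the $z_i$ orthogonal to $\lambda$ and to $U^s$.

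\medskip\emph{Step 2: the positions, and the maps $a,a'$.}
Choose the following positions, each item coming entirely after the preceding ones in the order.
\begin{enumerate}
\item One line, the \emph{pivot}.
\item All the roots.
\item A set of $r$ \emph{dependent} lines, whose positions form an affine basis of $\mathcal P$. Each of them, at position $m$ say, is accompanied by four lines at positions $m-x$, $m-2x$, $m-y$, $m-2y$, for some $x,y$ positive on $h_0$.
\item For each generator $x_i$, six lines at positions $m-\nu x_i$, for some $m$ and $\nu=0,2,3,4,5,7$.
\end{enumerate}
The remaining lines may be placed anywhere. We use them to arrange
\begin{align}
\sum_{\rm lines}m_j&=\lambda\cdot(a-a'),\label{linear}\\
\mu(L_M,h,h)&=q(a(h),a(h))+q(a'(h),a'(h))-\sum_{\rm lines}m_j(h)^2.\label{quadratic}
\end{align}

Choose $t\in H^*$ with $t(L_M)=1$, and put $t'=\mu(L_M,L_M,\cdot)-Vt\in\mathcal P$. Set
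$$a'=tL,\qquad a=tL+t'v+u,$$
where $u$ is a map, still to be chosen, from $H/\Z L_M$ to the sublattice of (R2). The right side of (\ref{linear}) does not depend on $u$. Set aside a reserve of $3\binom{r-1}2+8(r-1)$ lines, and place all the others so that their positions already satisfy (\ref{linear}).

Let $R$ be the left side minus the right side of (\ref{quadratic}), computed with $u=0$ and without the reserve. By the choice of $t'$, the class $L_M$ lies in the radical of $R$. The form $R$ is also even. Indeed, the Wu formula gives $Lh^2+L^2h\equiv w_2Lh\pmod2$ in both $M$ and $X$, while
$$\sum m_j^2\equiv\sum m_j=L(kL-K_X)(a-a')\pmod 2.$$
So both sides of (\ref{quadratic}) are congruent to $(1+k)\mu(L_M,L_M,h)$.

We now place the reserve so that its positions have sum zero and $R+\sum m_j^2$ is $\kappa$ times an even form. Let $\xi_i$ be a basis of $\mathcal P$. The triple $\xi_i$, $\nu\xi_j$, $-\xi_i-\nu\xi_j$ changes the $(i,j)$ entry by $\nu$, and changes no other off-diagonal entry. Four pairs $\pm\nu\xi_i$ then adjust the $(i,i)$ entry modulo $2\kappa$, by Lagrange's four-square theorem. Only the positions modulo $2\kappa$ matter, so they can be made distinct. Every even form of rank $r-1$ is induced by a map to $U^{r-1}$, so some $u$ gives (\ref{quadratic}).

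\medskip\emph{Step 3: the classes.}
Call a wall \emph{free} if it is not a dependent line. Give the pivot the class $c-Tf_1$, for an integer $T$. Give $2s$ of the roots the classes
$$e_1-f_1,\qquad e_1+e_2-f_2,\qquad e_1-f_1+e_\alpha,\qquad e_1-f_1+f_\alpha\quad(2\le\alpha\le s),$$
which form a basis of $U^s$. Give each other root a class $z_i+e_1+\nu f_1$, and each other free line a class $c+z_i+e_1+\nu f_1$. Here a different $z_i$ is used each time, and $\nu$ is chosen to give the required square. Exactly $b_3(M)/2$ of the $z_i$ are left unused.

The free classes are part of a basis of $\Lambda/A'$. In particular they satisfy $C\cdot\lambda^\perp=\Z$. The equations
\begin{equation}\label{relations}
\sum C_j=N+\psi N,\qquad\sum m_j(h)C_j=a(h)-\psi a'(h)\quad(h\in H)
\end{equation}
now determine the classes of the dependent lines. These have $\lambda\cdot C=1$, by (\ref{linear}) and the equality $\ell=2\lambda\cdot N$. Since the free classes are independent modulo $A'$, we have $\ker\Phi=H\oplus\Z\tau$, and $\coker\Phi$ is free of rank $b_3(M)/2$.

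Every root satisfies $C_j\cdot f_1=1$. The pivot is the only wall before a root whose class depends on $T$. So for a root, $w_j\cdot C_j$ is an affine function of $T$ with positive slope. Fix $T$ so large that all these numbers are positive. From now on we only alter lines in items (3) and (4), which does not affect them.

Call a family of integers $(\gamma_j)$ a \emph{relation} if $\sum\gamma_j=0$ and $\sum\gamma_jm_j=0$. For a relation supported on lines and a vector $y\in U^s$, replacing each $C_j$ by $C_j+\gamma_jy$ preserves (\ref{relations}). It also preserves the kernel and the image of $\Phi$, and the free classes remain part of a basis of $\Lambda/A'$.

Assign to each dependent line $C$ its own plane $\langle e_\alpha,f_\alpha\rangle$, with $\alpha\ge2$. With its four companions, $C$ carries two relations $(1,-2,1)$ whose supports meet only in $C$. Using the first with a multiple of $f_\alpha$, arrange that $C\cdot e_\alpha=1$. Using the second with a multiple of $e_\alpha$, change $C^2$ by any even integer. Since $C^2\equiv k\pmod2$, we can reach $C^2=-2-k$. The squares of the companions do not change.

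By (R1), Lemma \ref{walls} now applies. It gives a symplectic manifold $M'$ with $H^2(M')=H$, $c_1=-kL_M$ and $b_3(M')=b_3(M)$. Let $\mu',p'$ be its invariants. Polarizing (\ref{mu}) shows that $\mu'(L_M,h,h)$ is the right side of (\ref{quadratic}). By (\ref{p}), $p'(L_M)=P$.

\medskip\emph{Step 4: the cubic form and the Pontryagin class.}
The difference $(\mu-\mu',p-p')$ therefore descends to $H/\Z L_M$. Applying Theorem \ref{WJ} to $W=kL_M+2h$ in both manifolds shows that it satisfies the congruence of Lemma \ref{cubes}. So it equals $\sum n_i(x_i^3,4x_i)$ for some integers $n_i$.

Fix $i$, and a plane $\langle e,f\rangle$ among the $e$ planes with $\alpha\ge2$ that are still unassigned. On the six lines of $x_i$, let $\gamma$ be the relation $(1,-2,1)$ supported on $\nu=0,2,4$. Let $\gamma'$ be the one supported on $\nu=3,5,7$. Replace each $C_j$ by $C_j+n_i\gamma_je+\gamma_j'f$. The squares, and the products with $A$, do not change.

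By (\ref{mu}) and (\ref{p}), a unit change in the product of two walls, at positions $m$ and $m'$ with $m$ first, changes $(\mu',p')$ by
$$\phi(m,m')=(3m'^2m-m'^3,\ 3m-m').$$
This is affine in $m$, and
$$\phi(m,m')-\phi(m',m)=\big((m-m')^3,\ 4(m-m')\big).$$

The families $(C_j\cdot e)$ and $(C_j\cdot f)$, computed before the replacement, are relations, by (\ref{relations}). They are supported on roots and dependent lines, all of which precede the six lines. As $\phi$ is affine in $m$, they contribute nothing. For the same reason, the products $n_i\gamma_j\gamma_l'$ would contribute nothing if the support of $\gamma$ came entirely before that of $\gamma'$. Exactly one pair is in the other order, namely $\nu=3,4$. So $(\mu',p')$ changes by $n_i(x_i^3,4x_i)$.

After doing this for each $i$, with a new plane each time, Lemma \ref{walls} gives a symplectic manifold with the same invariants as $M$. Theorem \ref{WJ} completes the proof.\qed

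\section{Lagrangian spheres in long Lefschetz fibrations}\label{spheres}

\subsection{Spheres orthogonal to the fibre}\label{matching}
Fix a finite list of \emph{blocks}. A block is a symplectic Lefschetz fibration over $S^2$, with fibre $\Gamma$ of genus $g\ge5$ and nonseparating vanishing cycles, whose form is a product near two marked fibres. A \emph{chain} $\pi:D\to S^2$ is a fibre sum of $q$ blocks from the list, glued one after another along marked fibres. Let $\Omega$ be the resulting symplectic form and $F$ the class of the fibre. We equip $D$ with $\omega=\Omega+\pi^*\beta$, where $\beta\ge0$ has total area $q$. Up to isotopy, $\omega$ does not depend on $\beta$.

Assume that $[\omega]=K_D=k\lambda$ for an integral class $\lambda$. Then $\lambda$ defines a $k$-spin structure $\varphi$ on $\Gamma$, which the monodromy preserves. We regard $\varphi$ as a winding number function modulo $k$; it is trivial for $k=1$. A nonseparating simple closed curve $c$ is \emph{$\varphi$-admissible} if $\varphi(c)=0$. All vanishing cycles are $\varphi$-admissible. A block is \emph{full} if its monodromy group is the whole stabilizer $\Mod(\Gamma)[\varphi]$.

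We use the following facts \cite[Theorem B]{CS}, \cite{Sa}. Let $\tilde\varphi$ be a $(2g-2)$-spin structure lifting $\varphi$.
\begin{itemize}
\item The group $\Mod(\Gamma)[\tilde\varphi]$ is generated by the twists about $2g$ curves that are $\tilde\varphi$-admissible and form a basis of $H_1(\Gamma)$.
\item The group $\Mod(\Gamma)[\varphi]$ is generated by these, together with the twist about a nonseparating curve $c_0$ with $\tilde\varphi(c_0)=k$.
\item Each of the two groups is transitive on its admissible curves.
\end{itemize}

The critical values of each block lie in a disc of the base with trivial boundary monodromy. Over the boundary of such a disc, each loop in $\Gamma$ sweeps out a \emph{rim torus}.

\begin{pro}\label{match}
Suppose that the chain contains three consecutive full blocks, and that of any two consecutive blocks at least one is full. Suppose that some class $y$ has $F\cdot y=0$ and $\lambda\cdot y=1$. If $q$ exceeds a bound depending only on the list, then $\langle F,\lambda\rangle^\perp\subset H_2(D)$ is spanned by Lagrangian spheres, each of which has intersection number $\pm1$ with some rim torus.
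\end{pro}

\begin{proof}
Call an embedded arc between two critical values \emph{matching} if its two vanishing cycles are isotopic. The two thimbles and the isotopy form a totally real sphere $x$. So $K_D\cdot x=0=F\cdot x$, and hence $\Omega\cdot x=0$. The two vanishing cycles are therefore Hamiltonian isotopic.

Adding to $\Omega$ an exact form $d(\chi H_t\,dt)$, supported over a small disc on the arc, makes them equal under parallel transport. If $\beta$ is concentrated near this disc and $q$ is large, the linear path between the two forms is symplectic. By Moser's theorem, $x$ is then represented by an $\omega$-Lagrangian sphere. The bound on $q$ depends only on the arc and on the blocks that it crosses. Up to translation along the chain, we shall use only finitely many arcs, so the bound is uniform.

Let $\mathcal T$ be the free abelian group on a distinguished system of thimbles. Then $F^\perp/\Z F$ is a quotient of $\ker(\mathcal T\to H_1(\Gamma))$. Let $\mathcal Q$ be the quotient of $\mathcal T$ by the classes of the matching arcs that we now describe.

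The product of the twists of a block is trivial. Hence Hurwitz moves realize global conjugation by any element of its monodromy group \cite{Au}. So in a full block, every $\varphi$-admissible curve is the vanishing cycle of some embedded path. Each basic thimble outside the three given blocks therefore matches a thimble of the nearest full block in their direction. By induction along the chain, $\mathcal Q$ is generated by the thimbles of the three blocks.

Among these three blocks, two thimbles with the same oriented vanishing cycle $c$ match if they lie in different blocks. So $c$ has a well-defined class $[c]\in\mathcal Q$. Take thimbles for $c$ and $c'$ in the first two blocks, apply a Hurwitz move, and match the result in the third block. This gives
$$[\tau_c^{\pm1}c']=[c']\pm(c'\cdot c)[c].$$
Since the thimbles of three blocks form a finitely generated group, finitely many of these arcs already give all these relations.

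Let $\mathcal Q_0\subset\mathcal Q$ be spanned by the $2g$ curves above. It maps isomorphically to $H_1(\Gamma)$. By transitivity, it contains $[c]$ for every $\tilde\varphi$-admissible $c$, and $\mathcal Q=\mathcal Q_0+\Z[c_0]$. Put $\nu=(2g-2)/k=\lambda\cdot F$. If $c$ is $\tilde\varphi$-admissible, then so is $\tau_{c_0}^\nu c$, whence $\nu(c\cdot c_0)[c_0]\in\mathcal Q_0$. It follows that $\nu[c_0]\in\mathcal Q_0$. So the kernel of $\mathcal Q\to H_1(\Gamma)$ has order at most $\nu$.

Let $\mathcal S$ be the span of our spheres. We have shown that $F^\perp/(\mathcal S+\Z F)$ has order at most $\nu$. The class $\lambda$ maps this group onto $\Z/\nu$, hence isomorphically. Therefore $\mathcal S=F^\perp\cap\lambda^\perp$.

Finally, each arc can be chosen to cross exactly once the boundary of the disc containing one of its endpoints. As its vanishing cycle is nonseparating, the sphere meets a rim torus once.
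\end{proof}

\subsection{A sphere crossing every fibre}
Let $Z$ be the blow-up of $\PP^2\supset\C^2$ at the origin, with exceptional curve $E$. Let $O\subset Z$ be the preimage of the unit ball, and let $\eta_0$ be the ample class $\mathcal O(2)-E$. On $Y=Z\times\PP^1$, let $F$ be the class of $Z\times\{\rm pt\}$.

\begin{pro}\label{cross}
There is $b_0$ with the following property. For all integers $b\ge b_0$ and $J\ge2$, there are a K\"ahler form $\theta$ on $Y$ in the class $b(\eta_0+JF)$ and a divisor $D_0\in|b(\eta_0+JF)-K_Y|$, whose smooth part contains a $\theta$-Lagrangian sphere $\Sigma\subset O\times\PP^1$ with $F\cdot\Sigma=1$.
\end{pro}

What matters is that $b_0$ does not depend on $J$.

\begin{proof}
Fix a K\"ahler form in the class $\eta_0$ and a small $c>0$. Give $\PP^1$ a metric made of $J-2$ flat cylinders of area $1$ and two fixed caps, of areas $1-c$ and $1+c$. The product forms $\omega_J$ on $Y$ have uniformly bounded geometry.

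Near each junction circle, write the area form as $dy\wedge dx$, with $x\in\R/\Z$ and the circle at $y=0$. In a fixed Darboux chart of $O$, the graph of
$$(x,y)\mapsto\big(\sqrt{(c-y)/\pi}\,e^{2\pi ix},\,0\big)$$
is an isotropic annulus. Extend these germs to an annulus over one cylinder and to a disc over each cap. Since $\eta_0\cdot E=1$, we can give their projections to $O$ the areas $-1$, $c-1$ and $-c-1$. Each piece then has total area zero.

The Stiefel manifold of unitary $2$-frames in $\C^3$ is simply connected. So Gromov's $h$-principle for subcritical isotropic embeddings \cite{EMi} makes the three pieces isotropic and embedded, relative to the germs. Repeating the middle piece gives isotropic spheres $\Sigma_J\subset O\times\PP^1$, with $F\cdot\Sigma_J=1$ and uniformly bounded geometry. All constants below are independent of $J$.

Let $\mathcal L$ be the prequantum bundle of $\omega_J$, and let $\delta$ be the distance to $\Sigma_J$. The bundle $\mathcal L|_{\Sigma_J}$ has a parallel unit section. Extend it along normal geodesics and multiply by the appropriate Gaussian, as in \cite{AGM}. On a tube of fixed radius, we obtain a section $s_0$ with
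$$e^{-C\delta^2}\le|s_0|\le e^{-\delta^2/C},\qquad\bar\partial s_0=O(\delta^2)s_0.$$

Exterior multiplication by the unit bivector of $\Sigma_J$ is a complex linear map $TY\to K_Y^{-1}$ along $\Sigma_J$, with kernel $T\Sigma_J\otimes\C$. Let $w$ be a section of $K_Y^{-1}$ on the tube that vanishes on $\Sigma_J$ and has this map as its derivative. Then $\bar\partial w=O(\delta)$. Put $s=\chi\sqrt b\,w\,s_0^b$, where $\chi$ is a fixed cutoff function.

Measure from now on in the metric $\theta=b\omega_J$. Then $\bar\partial s$ and its derivatives are $O(b^{-1/2})$ in supremum norm. By the Bochner--Kodaira formula, the Laplacian $\Box$ on $(0,1)$-forms with values in $\mathcal L^b\otimes K_Y^{-1}$ has a uniform positive lower bound. Such a bound persists after conjugation by $e^{\varepsilon d}$, for a distance function $d$ and a fixed small $\varepsilon$. So $\Box^{-1}$ decays exponentially off the diagonal. Since volume growth is uniformly polynomial, local elliptic estimates show that $u=\bar\partial^*\Box^{-1}\bar\partial s$ is $O(b^{-1/2})$ in $C^2$.

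Let $D_0$ be the zero set of the holomorphic section $s-u$. On the unit tube around $\Sigma_J$, it is a graph of $C^2$-size $O(b^{-1/2})$ over the symplectic submanifold $\{w=0\}$, in which $\Sigma_J$ is Lagrangian. The two induced forms differ by $d\alpha$, where $\alpha$ is $O(b^{-1/2})$ in $C^1$. For large $b$, Moser's isotopy is defined near $\Sigma_J$ up to time one, and it carries $\Sigma_J$ to the required sphere.
\end{proof}

\section{Threefolds with large monodromy}\label{ends}

\begin{TC}
Fix $k$, $r\ge2$ and $\beta\ge0$. Let $(V_i,P_i)$ be admissible pairs with $V_i\to\infty$ and $P_i/V_i\to0$. Then for infinitely many $i$, the pair $(V_i,P_i)$ belongs to an $(r,\beta)$-rich end.
\end{TC}

\subsection{Surfaces of positive signature}
\begin{lem}\label{surface}
For every large even $m$, there is a simply connected projective surface $S$, with $K_S$ divisible by $2$, and a very ample class $\eta$ on $S$, such that
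$$C^{-1}m^2\eta^2\le\sigma(S)\le Cm^2\eta^2,\qquad0\le K_S\cdot\eta\le Cm\,\eta^2.$$
Here $\sigma$ is the signature and $C$ does not depend on $m$.
\end{lem}

\begin{proof}
Let $Z_0\subset(\PP^1)^3$ be the del Pezzo surface $u_1u_2u_3=1$. Let $G_i$ be its three fibre classes, and $G=G_1+G_2+G_3=-K_{Z_0}$. Take $t=m\nu$, with $\nu$ even and large compared with $m$. The three curves $\Delta_i=\{u_i^t=1\}$, with equations $\delta_i$, meet each other in $t^2$ triple points. Choose general curves $\Theta_i\in|mG|$, with equations $\theta_i$.

Over $Z_0$, take the fibre product of three $\PP^1$-bundles with homogeneous coordinates $z_i,w_i$ of classes $\zeta_i$ and $\zeta_i+G-\nu G_i$. Inside it, let $S'$ be the surface
$$\theta_iz_i^m=\delta_iw_i^m\qquad(i=1,2,3).$$
It is smooth except for one ordinary $m$-fold point over each triple point. Let $S$ be the blow-up of these points, with exceptional divisor $E$. By adjunction,
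$$K_S=(\nu-4)G-2\sum\zeta_i+m\sum(\zeta_i+G)-(m-2)E,$$
which is divisible by $2$.

Each $\zeta_i+G$ is globally generated, so $\xi=\sum(\zeta_i+G)+G$ is very ample on $S'$. The ideal of the singular points is $(z_1,z_2,z_3)$, so $\xi-E$ is globally generated on $S$. Hence $\eta=2\xi-E$ is very ample.

Let $W$ be the blow-up of $Z_0$ at the triple points and at the points of $\Delta_i\cap\Theta_i$. Then $S\to W$ is a $(\Z/m)^3$-cover. It is branched with order $m$ along the proper transforms of the $\Delta_i$ and $\Theta_i$, and along the exceptional curves $E_W$ over the triple points. The group $\pi_1(S)$ is the kernel of the map from the orbifold fundamental group of $W$ to $(\Z/m)^3$.

The meridian $\alpha_i$ of $\Theta_i$ is central, by Nori's argument \cite{No}. Indeed, a general member of $|mG|$ near $\Theta_i$ carries the whole fundamental group of the complement of the six curves, and it lies in a tubular neighbourhood of $\Theta_i$. The exceptional curves over $\Delta_i\cap\Theta_i$ are unbranched, so every meridian of $\Delta_i$ equals $\alpha_i^{-1}$. Thus the orbifold group is $(\Z/m)^3$, and $\pi_1(S)=1$.

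Up to $O(t)$, we have $3\sigma(W)=-3t^2$, and the squares of the branch curves add up to $-4t^2$. So Hirzebruch's signature formula for branched covers gives
$$3\sigma(S)=m^3\big(-3+4(1-m^{-2})\big)t^2+O(t).$$
Apart from terms that contribute $O(t)$ to the products below, $m\eta$ is the pull-back of $2tG-E_W$, and $K_S$ is the pull-back of $(1-\frac1m)tG-(1-\frac2m)E_W$. Hence
$$\eta^2=23mt^2+O(t),\qquad K_S\cdot\eta=(11m^2-10m)t^2+O(t).\qedhere$$
\end{proof}

\subsection{The threefolds}
Fix a power of two $b\ge\max(8,b_0)$, and then a surface $S$ as in Lemma \ref{surface}, with $m$ large. Three general sections of $\eta$ give a finite map $\pi:S\to\PP^2$. After a projective transformation, $\pi$ is unramified over the closed unit ball. All other points chosen below lie away from this ball and from the branch curve.

Let $\tilde S$ be the blow-up of $S$ along $\pi^{-1}(0)$ and at between one and four further points, with exceptional curves $E_i'$. Their number is chosen in Section \ref{numbers}. The map $\pi$ lifts to $\tilde S\to Z$. For $d\equiv1\pmod8$, put
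$$N_S=\pi^*(b\eta_0-K_Z)+d\eta-(7k+1)\sum E_i'.$$
Then
$$K_{\tilde S}+N_S=b\,\pi^*\eta_0+K_S+(d+3)\eta-7k\sum E_i'=kL_S$$
for an integral class $L_S$. This class is primitive, because it has the coprime degrees $b/k$ and $7$ on exceptional curves. Write $\sigma=\sigma(\tilde S)$, and take the least $d$ for which
$$\epsilon=\sigma-3N_S^2-2N_S\cdot K_{\tilde S}<0.$$
By Lemma \ref{surface}, $d$ is comparable to $m$, and $|\epsilon|=O(m\eta^2)$.

The ideals of $\pi^{-1}(0)$ and of single points are generated by sections of $\eta$. Also, $N_S$ has degree at least $8$ on every exceptional curve. So, for large $m$, the class $N_S-\lceil d/2\rceil\eta$ is a sum of seven very ample classes. We can therefore apply the following theorem to $N_S$.

\begin{thm}[Banerjee--Salter \cite{BS}]\label{BS}
On a simply connected smooth projective surface, let $\mathcal N$ be the tensor product of a $6$-jet ample and a very ample line bundle. Then the monodromy group of the family of smooth curves in $|\mathcal N|$ is the stabilizer, in the mapping class group, of the higher spin structure defined by the maximal root of $K\otimes\mathcal N$.
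\end{thm}

Let $n_0$ be the least multiple of $b$ with $n_0\ge d$. We use four types of \emph{centres} in $\tilde S$. The first three are a fixed point, with weight $i=1$, $2$ or $3$. The fourth is a fixed fibre of $\pi$, with weight $i_*=\lfloor d/10k\rfloor$.

Take $q$ slots in a row, and assign centres to some of them. We require that the first four slots and the last one be empty, that each occupied slot be preceded by three empty ones, and that weight $1$ occur at least twice. Let $X$ be the blow-up of $\tilde S\times\PP^1$ along the assigned centres, placed in distinct fibres. With $\kappa=qn_0/k$, and summing over the exceptional divisors $E$ with their weights $i$, put
$$L=L_S+\kappa F-\sum iE,\qquad N=kL-K_X=N_S+(qn_0+2)F-\sum(ki+2)E.$$

Let $\mathcal C$ be a degeneration of $\PP^1$ to a chain of $q$ rational curves, one for each slot, with a section $t_j$ through each component. The blow-up $\mathcal X$ of $\tilde S\times\mathcal C$ along the products of the centres with their sections has general fibre $X$. Extend $N$ to $\mathcal X$, with degree $n_0$ on the inner components of the chain and $n_0+1$ on the two outer ones. Then $K+N$ has degree $n_0$ on every component.

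For each type of centre, the class $\eta+\sum t_j-\sum E$ is globally generated, the sums being taken over that type. The multiplicities $ki+2$ are at most $d/10+2$, and $K_S+3\eta$ is nef. It follows that $N$ is relatively very ample on $\mathcal X$, and that $K+N-\sum t_j$ is relatively ample. In particular, any smooth $D\in|N|$ gives an end $(X,L,D)$.

\begin{lem}\label{chain}
The surface $(D,k\omega_D)$ is a chain in the sense of Section \ref{matching}, with blocks from a list that does not depend on $q$. The blocks of the empty slots are full, and the rim tori are null-homologous in $X$.
\end{lem}

\begin{proof}
By symplectic parallel transport in a general member of $|N|$ on $\mathcal X$, the surface $D$ is the symplectic sum of the components of the central fibre. Central fibres with smooth components, transverse to the double locus, form a connected family. So do the K\"ahler forms in the class $K+N$. We may therefore choose both freely.

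Fix a smooth $\Gamma\in|N_S|$. For each kind of slot, fix a divisor that meets the two marked fibres in $\Gamma$. For an empty slot, take a base change of a Lefschetz pencil in $|N_S|$, with general branch values. Its monodromy group is that of the pencil, so the block is full by Theorem \ref{BS}.

For an occupied slot, take a general such divisor. Its fibre over the centre consists of a smooth connected curve and of smooth plane curves, each attached to it at $ki+2\ge3$ nodes. Its other singular fibres correspond to general points of the discriminant of $|N_S|$. So all vanishing cycles are nonseparating.

On each block, the class $K+N-F$ contains a K\"ahler form, which we deform to a product near the marked fibres. These forms give $\Omega$, and the $q$ omitted copies of $F$ give $\pi^*\beta$. The rim tori bound in $X$ because $H_1(\tilde S)=0$.
\end{proof}

Let $g$ be the genus of $\Gamma$. We have $\rho\le q\eta^2+O(1)$ as $q\to\infty$, while $g\ge d^2\eta^2/3$. Consider the rim tori of all the empty slots but one. They span an isotropic subspace, and they are independent, because they pair nondegenerately with classes made of thimbles from two full blocks. Hence, for large $q$,
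\begin{equation}\label{witt}
\min b^\pm(D)\ge gq\ge4\rho+q.
\end{equation}

\subsection{The monodromy}
\begin{lem}\label{two}
The surface $D$ contains two disjoint Lagrangian spheres $\Sigma,\Sigma'$ with $F\cdot\Sigma=F\cdot\Sigma'=1$.
\end{lem}

\begin{proof}
Let $f:X\to Y=Z\times\PP^1$ be the natural map, and apply Proposition \ref{cross} with $J=qn_0/b$. The class $N-f^*D_0$ contains an effective divisor $R'$ that misses $f^{-1}(O\times\PP^1)$. To obtain it, pull back $d$ lines of $\PP^2$ that avoid the ball and pass sufficiently often through the images of the other blown-up points. If $R$ is the ramification divisor of $f$, then $kL=f^*[\theta]+R+R'$.

Let $\omega_1$ be a K\"ahler form in the class $kL$, and write
$$\omega_1+dd^c\phi=f^*\theta+[R+R'].$$
The function $\phi$ tends to $-\infty$ along $R+R'$, and $f^*\theta$ is positive elsewhere. Replace $\phi$ by a regularized maximum of $\phi$ and a very negative constant. This gives a K\"ahler form in the class $kL$ that equals $f^*\theta$ near the lifts of the sphere of Proposition \ref{cross}.

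Two of these lifts are disjoint Lagrangian spheres in the smooth part of $f^*D_0+R'\in|N|$. By Moser's theorem, they persist in a nearby smooth member.
\end{proof}

\begin{pro}
For large $q$, the end $(X,L,D)$ satisfies (R1).
\end{pro}

\begin{proof}
Dehn twists in Lagrangian spheres act as reflections. We enlarge the lattice spanned by such spheres in three stages.

The vanishing cycles of $|N|$ are represented by Lagrangian spheres \cite{Se}. They span $A^\perp$ and form a single orbit \cite{La}. The system $|N|$ generates jets of high order at a general point, so they include the vanishing cycles of $x^3+y^3+z^4$. Thus Theorem \ref{Ebeling} applies to $A^\perp$.

Suppose that it applies to a set $\Delta$ in $\Lambda_0$, where $\Lambda_0$ is either $A^\perp$ or $\Lambda_1=\langle F,\lambda\rangle^\perp$. Let $\alpha$ be a Lagrangian sphere with $\alpha\cdot y=1$ for some $y\in\Lambda_0$. By (\ref{witt}) and Lemma \ref{planes}, there is a plane $\langle e,f\rangle\subset A^\perp$ orthogonal to $\alpha$ and $y$. For suitable $\nu$, the vector $\delta=y+e+\nu f$ has square $-2$, so it belongs to $\Delta$. Since $\alpha\cdot\delta=1$, the two reflections carry $\delta$ to $\pm\alpha$. So adjoining such spheres to $\Delta$, and closing up under reflections, again gives a single orbit.

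A line in an exceptional divisor of weight $1$ has $L$-degree $1$ and $F$-degree $0$. The sections of $N$ generate the ideal of two such lines, taken in different divisors. So some smooth member of $|N|$ contains two disjoint lines $C_0,C_0'$. Proposition \ref{match} therefore applies. As the rim tori lie in $A^\perp$, we conclude that Theorem \ref{Ebeling} applies to $\Lambda_1$.

Pairing with $\Sigma$ and $C_0$ shows that $\langle F,\lambda\rangle$ is primitive. Suppose that $\Sigma\cdot\Lambda_1\subset p\Z$ for a prime $p$. Then $\Sigma\equiv xF+y\lambda\pmod p$. Pairing with $\Sigma'$ gives $x\equiv0$. Then $\Sigma^2=-2$ forces $p=2$ and $\Sigma\equiv\lambda\pmod2$. This cannot hold for both $\Sigma$ and $\Sigma'$, since $(\Sigma-\Sigma')/2$ would be a vector of square $-1$ in the even lattice $\lambda^\perp$. So one of the two spheres can be adjoined, and Theorem \ref{Ebeling} applies to $\lambda^\perp=\Lambda_1\oplus\Z\Sigma$. This proves the statements of (R1) on $O^\#(\lambda^\perp)$ and on Lagrangian spheres.

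Finally, let $\lambda\cdot C=1$, $C^2=-2-k$ and $C\cdot\lambda^\perp=\Z$. The last condition says that $\langle\lambda,C\rangle$ is primitive. The line $C_0$ has the same properties, as one sees by pairing with $C_0'$ and $\lambda$. Apply Eichler's criterion in $\lambda^\perp$ to the vectors $\lambda^2C-\lambda$ and $\lambda^2C_0-\lambda$. It gives a symplectomorphism carrying the symplectic sphere $C_0$ into the class $C$.
\end{proof}

\subsection{The numerical invariants}\label{numbers}
\begin{proof}[Proof of Theorem C]
Without centres, the invariants of $X$ are
$$V=6\kappa L_S^2,\qquad P=6\kappa\epsilon-24N_S\cdot L_S.$$
So each slot contributes to $(V,P)$ the vector $z_0=(6n_0/k)(L_S^2,\epsilon)$, whose second coordinate is negative and $O(m^2\eta^2)$. Blowing up a point with weight $i$ contributes
$$z_i=\big(-2i^3,\ 6i(ki+2)^2-8i\big).$$
The fourth type of centre contributes $z_*=\eta^2z_{i_*}$, whose second coordinate is positive and comparable to $m^3\eta^2$. Hence, for large $m$, both coordinates of $4z_0+z_*$ are positive; the first is twice a sum of volumes of components of the central fibre of $\mathcal X$.

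Our ends thus realize a translate of the semigroup generated by
$$z_0,\qquad4z_0+z_*,\qquad4z_0+z_1,\qquad4z_0+z_2,\qquad4z_0+z_3.$$
Its cone contains $(1,0)$ in its interior. So it contains every point of the group that it generates for which $V$ is large and $P/V$ is small. It remains to identify the coset.

For $k=1$, use the coordinates $(V/2,(P-V)/48)$. Then $z_1,z_2,z_3$ are $(-1,1)$, $(-8,4)$, $(-27,10)$, and they generate all admissible pairs.

For $k=2$, use the coordinates $(V/2,(P-4V)/96)$. Then $z_1,z_2,z_3$ are $(-1,1)$, $(-8,5)$, $(-27,14)$, and they generate $\Z^2$. Every $z_i$ is integral in these coordinates. Since $4\mid\kappa$, Noether's formula gives
$$(P-4V)/24\equiv L_S\cdot K_{\tilde S}-2L_S^2\pmod4.$$
The right side does not depend on $d\equiv1\pmod 8$, and each curve $E_i'$ changes it by the odd number $105$. Pass to a subsequence on which $(P_i-4V_i)/24$ is constant modulo $4$, and choose the number of curves $E_i'$ accordingly.

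So all but finitely many pairs of the subsequence are realized, with $q$ comparable to $V_i$. We have proved (R1) for large $q$.

For (R2), take for $v$ an exceptional divisor of weight $1$. On $H^2(\tilde S)$, the form $q(\cdot,\cdot)$ is $\kappa$ times the intersection form. For large $m$, Lemma \ref{planes} gives $U^{r-1}\subset H^2(\tilde S)$ orthogonal to $L_S$ and $K_{\tilde S}$, and hence $q$-orthogonal to $L$, $K_X$ and $v$.

For (R3), the number $\ell$ is a sum of positive contributions of the slots, so it tends to infinity. The second inequality follows from (\ref{witt}). For the third, we have $p_1(X)L\le3\sigma\kappa$ and $P=o(q)$, so
$$\ell=\tfrac13\big(2p_1(X)L-P\big)\le2\sigma n_0q+o(q).$$
At least three quarters of the slots are empty, and each of these has at least $n_0\chi(\tilde S)$ critical points. The Bogomolov--Miyaoka--Yau inequality gives $\chi(\tilde S)\ge3\sigma$. Therefore
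$$b_2(D)\ge\tfrac94\sigma n_0q-O(1).$$
Since $\rho\le q\eta^2+O(1)$, and $\sigma n_0$ is much larger than $\eta^2$, the third inequality holds for large $q$.
\end{proof}

\begin{rmk}
The theorem does not reach the full existence problem. It prescribes neither the almost complex structure nor the class of the form: our forms have $c_1=-kL_M$ and a class close to $L_M$, for a large primitive class $L_M$. Torsion in $H_2$ and nontrivial fundamental groups are not treated. The hypothesis $b_2\ge2$ is used twice, to make $L_M^3$ large and to give the walls distinct positions.
\end{rmk}

\begin{qst}
Is every simply connected six-manifold with $H^2\cong\Z$ and nonzero cubic form symplectic? In particular, is every smooth homotopy $\C\PP^3$ symplectic?
\end{qst}

\begin{thebibliography}{AGM}

\bibitem[Au]{Au} D. Auroux, \emph{A stable classification of Lefschetz fibrations}, Geom. Topol. 9 (2005).

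\bibitem[AGM]{AGM} D. Auroux, D. Gayet, J.-P. Mohsen, \emph{Symplectic hypersurfaces in the complement of an isotropic submanifold}, Math. Ann. 321 (2001).

\bibitem[BS]{BS} I. Banerjee, N. Salter, \emph{Monodromy and vanishing cycles for sufficiently ample linear systems on simply connected surfaces}, preprint (2025).

\bibitem[Be]{Be} A. Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. 1194 (1986).

\bibitem[BM]{BM} M. Bertelson, G. Meigniez, \emph{Conformal symplectic structures, foliations and contact structures}, arXiv:2107.08839.

\bibitem[CS]{CS} A. Calderon, N. Salter, \emph{Higher spin mapping class groups and Teichm\"uller components of strata of abelian differentials}, Adv. Math. 389 (2021).

\bibitem[Do]{Do} S. K. Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. 44 (1996).

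\bibitem[Eb]{Eb} W. Ebeling, \emph{An arithmetic characterisation of the symmetric monodromy groups of singularities}, Invent. Math. 77 (1984).

\bibitem[EMi]{EMi} Y. Eliashberg, N. Mishachev, \emph{Introduction to the $h$-principle}, Grad. Stud. Math. 48 (2002).

\bibitem[EM]{EM} Y. Eliashberg, E. Murphy, \emph{Making cobordisms symplectic}, J. Amer. Math. Soc. 36 (2023).

\bibitem[FP]{FP} J. Fine, D. Panov, \emph{The diversity of symplectic Calabi--Yau six-manifolds}, arXiv:1108.5944.

\bibitem[Gh]{Gh} P. Ghosh, \emph{Gauge theory and symplectic structures}, arXiv:2609.02699.

\bibitem[Go]{Go} R. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. 142 (1995).

\bibitem[GHS]{GHS} V. Gritsenko, K. Hulek, G. K. Sankaran, \emph{Abelianisation of orthogonal groups and the fundamental group of modular varieties}, arXiv:0810.1614.

\bibitem[GS]{GS} V. Guillemin, S. Sternberg, \emph{Birational equivalence in the symplectic category}, Invent. Math. 97 (1989).

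\bibitem[HT]{HT} B. Hajduk, A. Tralle, \emph{Exotic smooth structures and symplectic forms on closed manifolds}, arXiv:math/0612586.

\bibitem[Ha]{Ha} M. Halic, \emph{On the geography of symplectic 6-manifolds}, Manuscripta Math. 99 (1999).

\bibitem[Hi]{Hi} F. Hirzebruch, \emph{Arrangements of lines and algebraic surfaces}, Progr. Math. 36 (1983).

\bibitem[IP]{IP} E.-N. Ionel, T. Parker, \emph{The symplectic sum formula for Gromov--Witten invariants}, Ann. of Math. 159 (2004).

\bibitem[Ju]{Ju} P. E. Jupp, \emph{Classification of certain 6-manifolds}, Proc. Cambridge Philos. Soc. 73 (1973).

\bibitem[KN]{KN} Y. Kawamata, Y. Namikawa, \emph{Logarithmic deformations of normal crossing varieties and smoothing of degenerate Calabi--Yau varieties}, Invent. Math. 118 (1994).

\bibitem[Ko]{Ko} A. Kovalev, \emph{Twisted connected sums and special Riemannian holonomy}, J. Reine Angew. Math. 565 (2003).

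\bibitem[La]{La} K. Lamotke, \emph{The topology of complex projective varieties after S. Lefschetz}, Topology 20 (1981).

\bibitem[No]{No} M. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole Norm. Sup. 16 (1983).

\bibitem[Sa]{Sa} N. Salter, \emph{Monodromy and vanishing cycles in toric surfaces}, Invent. Math. 216 (2019).

\bibitem[Se]{Se} P. Seidel, \emph{A long exact sequence for symplectic Floer cohomology}, Topology 42 (2003).

\bibitem[STY]{STY} I. Smith, R. P. Thomas, S.-T. Yau, \emph{Symplectic conifold transitions}, J. Differential Geom. 62 (2002).

\bibitem[Ta]{Ta} C. H. Taubes, \emph{The Seiberg--Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994).

\bibitem[Th]{Th} W. Thurston, \emph{Some simple examples of symplectic manifolds}, Proc. Amer. Math. Soc. 55 (1976).

\bibitem[Wa]{Wa} C. T. C. Wall, \emph{Classification problems in differential topology V: on certain 6-manifolds}, Invent. Math. 1 (1966).

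\end{thebibliography}

\end{document}
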